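\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\ks}{ks}
\DeclareMathOperator{\Int}{int}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\begin{document}

\title{Symplectic representatives for stable classes of $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed, oriented, smooth $4$-manifold is stably diffeomorphic to a minimal symplectic manifold, whatever its fundamental group and $w_2$-type. For a closed, oriented topological $4$-manifold $M$ and all large $k$, we show that $M\#k(S^2\times S^2)$ is homeomorphic to a symplectic manifold if and only if its Kirby--Siebenmann invariant vanishes and the sum of its Euler characteristic and signature is divisible by four. We also show that the $w_2$-type and the equivariant intersection form, which determine the stable class for aspherical $3$-manifold groups, do not do so for torsion-free hyperbolic groups.
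\end{abstract}

\maketitle

\section{Introduction}

Write $S_k$ for the connected sum of $k$ copies of $S^2\times S^2$. Closed smooth $4$-manifolds $M$ and $M'$ are \emph{stably diffeomorphic}, or lie in the same \emph{stable class}, when
\[ M\#S_a\cong M'\#S_b \]
for some $a,b\geq 0$.

Kasprowski, Land, Powell and Teichner \cite{KLPT} listed the stable classes whose fundamental group is that of a closed, oriented, aspherical $3$-manifold. They built a model for each spin class, and they proved that the $w_2$-type and the equivariant intersection form separate the classes. We take up both matters, models and invariants, for arbitrary fundamental groups. Our main result is that every stable class has a symplectic model. We also show that the invariants of \cite{KLPT} cease to be complete for hyperbolic groups.

The closest earlier result is Gompf's theorem that every finitely presented group $\pi$ is the fundamental group of a closed symplectic $4$-manifold \cite{Gom95}. Later work added control over the Euler characteristic and signature \cite{Par07}, and produced Lefschetz fibrations with prescribed fundamental group \cite{ABKP}, including spin ones \cite{AB}. A stable class carries more information than these data. By Kreck's theory \cite{Kre} it amounts to a bordism class over $B\pi$, whose leading term is the image of the fundamental class in $H_4(\pi;\Z)$. For this term, the best earlier result known to us is that of Fine and Panov \cite{FP}, who represent some positive multiple of it by a symplectic manifold.

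\subsection*{Conventions}
Manifolds are oriented. Unless we say otherwise, $4$-manifolds are closed, connected and smooth, and homeomorphisms and diffeomorphisms preserve orientation. A symplectic manifold is oriented by its form. We write $\chi$ for the Euler characteristic, $\sigma$ for the signature, and $\Sigma_g$ for the closed surface of genus~$g$.

\subsection{Symplectic models}

\begin{theorem}\label{thm:stable}
Every closed, oriented, smooth $4$-manifold is stably diffeomorphic to a minimal symplectic $4$-manifold.
\end{theorem}

In the topological category, the copies of $S^2\times S^2$ on the symplectic side can be removed. A symplectic $4$-manifold is smooth, so its Kirby--Siebenmann invariant $\ks$ is zero. It is almost complex, so it satisfies $\chi+\sigma\equiv0\pmod 4$. In the stable range there are no other obstructions.

\begin{theorem}\label{thm:homeo}
Let $M$ be a closed, oriented, topological $4$-manifold. There is an integer $k_0$ such that, for every $k\geq k_0$, the following are equivalent.
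\begin{enumerate}
\item $M\#S_k$ is homeomorphic to a symplectic manifold.
\item $M\#S_k$ is homeomorphic to a minimal symplectic manifold.
\item $\ks(M)=0$ and $\chi(M)+\sigma(M)+2k\equiv 0\pmod 4$.
\end{enumerate}
\end{theorem}

Since $\chi+\sigma$ is always even, the congruence only fixes the parity of $k$. Thus a symplectic structure places no stable restriction on $\pi_2$, the $k$-invariant, the equivariant intersection form, or any other topological invariant of smooth $4$-manifolds.

\begin{cor}\label{cor:degree}\leavevmode
\begin{enumerate}
\item Every closed, oriented, topological $4$-manifold is the target of a degree one map from a minimal symplectic $4$-manifold.
\item For every finitely presented group $\pi$, every element of $H_4(\pi;\Z)$ is the image of the fundamental class of a minimal symplectic $4$-manifold with fundamental group~$\pi$.
\end{enumerate}
\end{cor}

Two natural strengthenings are false. One cannot write `diffeomorphic' in Theorem~\ref{thm:homeo}, because for smooth $M$ and $k\geq2$ the Seiberg--Witten invariants of $M\#S_k$ vanish, which rules out a symplectic form \cite{Tau}. Nor can one write `K\"ahler' in place of `symplectic', even in Corollary~\ref{cor:degree}(1), because no K\"ahler surface maps with nonzero degree to a closed real hyperbolic $4$-manifold \cite{CT}.

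\subsection{Invariants beyond $3$-manifold groups}

The \emph{quadratic $2$-type} of a $4$-manifold consists of $\pi_1$, the module $\pi_2$, the $k$-invariant and the equivariant intersection form. Its relation to the stable class is studied in \cite{KLPT,HH,KPT,HKPR}. The next result shows that the main theorem of \cite{KLPT} does not extend to hyperbolic groups. This remains so after adding the $k$-invariant and the image of the fundamental class to the invariants.

\begin{theorem}\label{thm:forms}
There are a torsion-free hyperbolic group $\pi$ and symplectic $4$-manifolds $M_0$ and $M_1$, with fundamental groups identified with $\pi$, such that:
\begin{enumerate}
\item their quadratic $2$-types are isomorphic over $\pi$;
\item their classes $w_2$ are pulled back from the same element of $H^2(\pi;\Z/2)$;
\item they have the same signature, Euler characteristic, and image of the fundamental class in $H_4(\pi;\Z)$;
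\item they are not stably homeomorphic.
\end{enumerate}
\end{theorem}

\subsection{Concluding remarks}

The proof of Theorem~\ref{thm:stable} starts from Baykur's decomposition of a $4$-manifold into two Lefschetz fibrations of opposite chirality \cite{Bay}, which builds on \cite{AM,EF}. We remove the negative critical points by subtracting positive ones, an operation used to construct surface bundles in \cite{EKKOS}. We then correct the fundamental group by Gompf's method of symplectic sums.

What is new is that all of this can be done within a given bordism class over the normal $1$-type. After enlarging the fibre, each negative vanishing cycle lies in a genus two subsurface that is trivial in $\pi$. The subtraction can be confined to that subsurface, and it then changes the bordism class only by a multiple of the $K3$ surface. We do not estimate $k_0$, and we do not prescribe the cohomology class of the symplectic form.

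\subsection*{Organisation of the paper}
Section~\ref{sec:sums} collects facts about normal $1$-types, sums and Lefschetz fibrations. In Section~\ref{sec:fibrations} we represent a bordism class, up to copies of $K3$, by a positive Lefschetz fibration. Section~\ref{sec:killing} corrects its fundamental group. Section~\ref{sec:proofs} adjusts the signature and Euler characteristic, and proves Theorems~\ref{thm:stable} and~\ref{thm:homeo} and Corollary~\ref{cor:degree}. Theorem~\ref{thm:forms} is proved in Section~\ref{sec:forms}.

\section{Normal $1$-types and sums of $4$-manifolds}\label{sec:sums}

\subsection{Normal $1$-types}

Fix a finitely presented group $\pi$ and an element $w\in H^2(B\pi;\Z/2)\cup\{\infty\}$. If $w=\infty$, let $\xi\colon B=B\pi\times BSO\to BSO$ be the projection. Otherwise let $B$ be the homotopy pullback of
\[ B\pi\xrightarrow{\,w\,}K(\Z/2,2)\xleftarrow{\,w_2\,}BSO, \]
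and let $\xi\colon B\to BSO$ be the resulting fibration. In both cases the fibre of $\xi$ is aspherical.

A \emph{$\xi$-structure} on a manifold is a lift of its stable normal bundle along $\xi$. It includes a map to $B\pi$, always denoted by $c$. Submanifolds with framed normal bundle inherit $\xi$-structures. We write $[X]\in\Omega_4(\xi)$ for the bordism class of a $4$-manifold with a $\xi$-structure.

A $\xi$-structure $X\to B$ is $2$-connected exactly when $c$ induces an isomorphism on fundamental groups and, in the case $w=\infty$, the universal cover of $X$ is not spin. Every $4$-manifold has a $2$-connected $\xi$-structure for suitable $\pi$ and $w$. See \cite[Section~3]{KLPT}.

\begin{theorem}[{Kreck \cite[Theorem~C]{Kre}}]\label{thm:kreck}
Two $4$-manifolds with $2$-connected $\xi$-structures that represent the same element of $\Omega_4(\xi)$ are stably diffeomorphic.
\end{theorem}

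Call a connected subset of a $\xi$-manifold \emph{$\pi$-null} if $c$ is trivial on its fundamental group. Then $c$ is null-homotopic on that subset. If $w\neq\infty$, the $\xi$-structure on a $\pi$-null submanifold is therefore given by a spin structure. If $w=\infty$ it is unique up to homotopy. \emph{When $w=\infty$, all requirements below that a spin structure should match a given $\xi$-structure are to be ignored.}

We give spin manifolds the $\xi$-structure with $c$ constant. A spin $4$-manifold $Y$ then represents $-\frac{\sigma(Y)}{16}[K3]$. For $x,y\in\Omega_4(\xi)$ we write $x\equiv y$ if $x-y$ is a multiple of $[K3]$.

Suppose that $F$ is a closed surface with a $\xi$-structure. We give $F\times\Sigma_h$ a $\xi$-structure by viewing $\Sigma_h$ as the boundary of a handlebody in $\R^3$ and pulling back along the projection to $F$. In particular $[F\times\Sigma_h]=0$.

\subsection{Sums}

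Let $G$ be a closed connected surface. Let $V$ be either $G\times D^2$, or $G\times D^2$ with one $2$-handle attached. Given an orientation preserving embedding $V\to X$ and an orientation reversing embedding $V\to X'$, put
\[ X\#_VX':=(X\sm\Int V)\cup_{\partial V}(X'\sm\Int V). \]
When $V=G\times D^2$ we also write $X\#_GX'$. We frame the normal bundle of $G\times\{0\}$ in $X$ using $D^2$, and in $X'$ using $D^2$ after a reflection.

\begin{lemma}\label{lem:sum}
Let $X$ and $X'$ have $\xi$-structures.
\begin{enumerate}
\item If the two induced structures on $G$ are homotopic, then $X\#_VX'$ has a $\xi$-structure that agrees with the given ones away from $V$, and
\[ [X\#_VX']=[X]+[X']. \]
\item Suppose that $V=G\times D^2$ and that $G$ is $\pi$-null in both manifolds. After a change of one framing, the hypothesis of (1) holds. The homotopy may be prescribed over one point of~$G$.
\item If $V=G\times D^2$ and $X'\sm\Int V$ is simply connected, then $\pi_1(X\#_GX')$ is the quotient of $\pi_1(X)$ by the normal closure of the image of $\pi_1(G)$.
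\end{enumerate}
\end{lemma}

\begin{proof}
(1) Attach $V\times[-1,1]$ to $(X\sqcup X')\times[0,1]$ along the two copies of $V$ at level $1$. This gives an oriented bordism from $X\sqcup X'$ to $X\#_VX'$. By hypothesis the $\xi$-structure extends over $G\times D^2\times[-1,1]$. What remains is, up to homotopy, at most one $3$-cell. The obstruction to extending over it lies in $\pi_2$ of the fibre of $\xi$, which is zero.

(2) Both structures on $G$ are spin structures. Changing a framing by a map $u\colon G\to S^1$ changes the induced spin structure by the mod~$2$ reduction of $u\in H^1(G;\Z)$. Every class in $H^1(G;\Z/2)$ is such a reduction. Since $G$ is $\pi$-null, the fundamental groups of the fibres of $\xi$ form a trivial local system over $G$. So every self-homotopy of the structure over one point extends over~$G$.

(3) This follows from van Kampen's theorem.
\end{proof}

From now on, sums along $\pi$-null surfaces are formed with a framing as in (2). The signature is additive under sums, and
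\[ \chi(X\#_GX')=\chi(X)+\chi(X')-2\chi(G). \]

\begin{theorem}[{Gompf \cite[Theorem~1.4]{Gom95}, Usher \cite{Ush}}]\label{thm:gompf}
Suppose that $X$ and $X'$ are symplectic, and that $G$ is symplectic with the same area in both. For every choice of framings, $X\#_GX'$ has a symplectic form that agrees with the given forms outside a small neighbourhood of $G$. If $G$ has positive genus and both $X$ and $X'$ are minimal, then $X\#_GX'$ is minimal.
\end{theorem}

The areas can always be made equal by rescaling the form on $X'$, and we do so without comment.

\begin{lemma}[{cf.\ \cite[Lemma~1.6]{Gom95}}]\label{lem:perturb}
Let $T_1,\dots,T_m$ be disjoint Lagrangian tori in $(X,\omega)$, each nonzero in $H_2(X;\R)$. An arbitrarily small perturbation of $\omega$ makes all of them symplectic.
\end{lemma}

\begin{proof}
Choose a class in $H^2(X;\R)$ that is nonzero on every $T_i$. Represent it by a closed form $\eta$ that restricts to an area form on each $T_i$. Then use $\omega+\epsilon\eta$ for small $\epsilon>0$.
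\end{proof}

The \emph{nucleus} $N$ is a regular neighbourhood of a cusp fibre and a section in an elliptic $K3$ surface. It is simply connected, its intersection form is even and hyperbolic of rank two, and its boundary is a homology sphere. A regular fibre $T\subset N$ meets the section sphere once, so $N\sm T$ is simply connected. A \emph{symplectic nucleus} in a symplectic manifold is a copy of $N$ for which $T$ is symplectic.

The $K3$ surface has a symplectic form admitting two disjoint symplectic nuclei; see \cite{GM} and \cite[Section~3]{Gom95}. Their fibres are images of coordinate tori in the Kummer construction. These are symplectic or Lagrangian for the standard form, and Lemma~\ref{lem:perturb} applies to the Lagrangian ones.

\subsection{Lefschetz fibrations}

Our reference for Lefschetz fibrations is \cite[Chapter~8]{GS}. We allow \emph{negative} critical points, at which the local complex model has the wrong orientation. A fibration without them is \emph{positive}. Fibres are connected and contain at most one critical point.

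A spin structure on a surface corresponds to a quadratic form $q$ on its first homology with $\Z/2$ coefficients. A Lefschetz critical point corresponds to a $2$-handle attached along its vanishing cycle $v$, with framing $\mp1$ relative to the fibre. A spin structure extends over this handle exactly when $q(v)=1$.

\begin{lemma}[{cf.\ \cite{Sti01}}]\label{lem:spin}
Let $X$ be a Lefschetz fibration over a closed surface, with a section of even self-intersection. Let $q$ be a spin structure on the fibre $F$ that is preserved by the monodromy and takes the value $1$ on every vanishing cycle. Then $X$ has a spin structure inducing~$q$.
\end{lemma}

\begin{proof}
The hypotheses on $q$ give a spin structure on the complement of a regular fibre. The obstruction to extending it over $X$ is a multiple of the Thom class of that fibre, and it maps to $w_2(X)$. Evaluating on the section shows that the multiple is zero.
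\end{proof}

We use two special sums. The \emph{fibre sum} is the sum along regular fibres. If both fibrations have sections, we join them, and their self-intersection numbers add. The \emph{section sum} of two fibrations over the same base is the sum along sections of self-intersection zero. For every choice of framing it is again a fibration, whose fibre is the connected sum of the two fibres.

\begin{definition}
A \emph{$\xi$-fibration} is a Lefschetz fibration $X\to C$ over a closed surface, with closed fibre $F$, together with a section $s$ and a $\xi$-structure on $X$, such that:
\begin{enumerate}
\item all vanishing cycles are nonseparating;
\item $s$ is $\pi$-null and has self-intersection zero;
\item $c_*\colon\pi_1(F)\to\pi$ is surjective.
\end{enumerate}
A \emph{killing system} is a finite family of nonseparating simple closed curves in $F\sm s$ that normally generate the kernel of $\pi_1(F)\to\pi$. The curves may intersect one another.
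\end{definition}

\section{Lefschetz fibrations in a given bordism class}\label{sec:fibrations}

This section is devoted to the following statement.

\begin{prop}\label{prop:fibration}
Let $M$ have a $\xi$-structure for which $c$ induces an isomorphism on fundamental groups. Then there is a positive $\xi$-fibration $X$ with $[X]\equiv[M]$, which has a killing system of at least four curves.
\end{prop}

\subsection{Two model fibrations}

For $h\geq1$, let $a_1,\dots,a_{2h}$ be a chain of simple closed curves in $\Sigma_h$ minus a disc. Thus consecutive curves meet once, and the others are disjoint. The chain relation among Dehn twists reads
\[ (t_{a_1}\cdots t_{a_{2h}})^{4h+2}=t_\partial. \]
Its square defines a positive Lefschetz fibration $Z(h)\to S^2$ with fibre $\Sigma_h$ and a section of self-intersection $-2$. Let $q_h$ be the quadratic form with $q_h(a_i)=1$ for all~$i$.

\begin{lemma}\label{lem:models}\leavevmode
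\begin{enumerate}
\item The manifold $Z(h)$ is spin, and it is symplectic with symplectic fibres. The complement of a regular fibre is simply connected.
\item There is a positive Lefschetz fibration $Z\to\Sigma_2$ with fibre $\Sigma_2$ and vanishing cycles $a_1,\dots,a_4$ (with repetitions). It has a section of self-intersection zero and a spin structure inducing $q_2$.
\item The curves $a_1,a_2$ extend to a geometric symplectic basis $a_1,a_2,e,f$ of $\Sigma_2$ on which $q_2$ takes the values $1,1,0,0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each $t_{a_i}$ preserves $q_h$, so Lemma~\ref{lem:spin} applies. The section shows that the fibre is nonzero in real homology, so \cite[Theorem~10.2.18]{GS} gives the symplectic form. The $a_i$ normally generate $\pi_1(\Sigma_h)$, which gives the last claim.

(2) The graph of an orientation reversing diffeomorphism of $\Sigma_2$ is a section of $\Sigma_2\times\Sigma_2\to\Sigma_2$ with self-intersection $+2$. Let $Z$ be the fibre sum of this bundle and $Z(2)$, and apply Lemma~\ref{lem:spin}.

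(3) The complement of $a_1\cup a_2$ has genus one. Its homology has basis $a_1+a_3$, $a_4$, and $q_2(a_1+a_3)=0$. So its Arf invariant is zero, and it contains the required curves $e$ and $f$.
\end{proof}

\subsection{A fibration with bounded fibres}

\begin{theorem}[{Baykur \cite[Theorem~5.1]{Bay}}]\label{thm:baykur}
Every $4$-manifold is a union $M=M_+\cup M_-$ along a common boundary, with the following properties. Both $M_+$ and $-M_-$ are positive Lefschetz fibrations over $D^2$, with bounded fibres and homologically nontrivial vanishing cycles. The two fibrations induce the same open book on $\partial M_+=\partial(-M_-)$.
\end{theorem}

Let $P$ be the page and $K=\partial P$ the binding. Insert a collar $\partial M_+\times[-1,1]$ between $M_+$ and $M_-$. It contains $K\times D^2\times[-1,1]=K\times D^3$. The complement
\[ M^\circ:=M\sm(K\times\Int D^3) \]
is a Lefschetz fibration over $S^2$ with fibre $P$. On its boundary $K\times S^2$, the fibration is the projection. Choose paths to the critical values, so that all vanishing cycles lie in one copy of $P$.

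The group $\pi_1(P)$ surjects onto $\pi_1(M_\pm)$, and hence onto $\pi_1(M)=\pi$. After a homotopy, the $\xi$-structure on $K\times D^3$ is pulled back from $K$. The fibre $P$ inherits a $\xi$-structure, and so does its double
\[ F_0=\partial(P\times[0,1])=P\cup_K\ol P. \]

\subsection{Enlarging the fibre}

Choose a disc $D\subset\Int\ol P$, on which we may take $c$ to be constant, and a point $p\in\Int\ol P\sm D$. Replace $D$ by a boundary connected sum $H$ of $n\geq2$ one-holed tori, which we call \emph{handles}. Give each handle the constant map to $B\pi$ and a spin structure of Arf invariant zero. The result is a closed surface $F=P\cup_KQ$ with a $\xi$-structure. Collapsing $H$ gives a map $F\to F_0$ over $B\pi$.

\begin{lemma}\label{lem:curves}
For $n$ sufficiently large, the following hold.
\begin{enumerate}
\item The kernel of $\pi_1(F)\to\pi$ is normally generated by finitely many nonseparating simple closed curves in $F\sm\{p\}$, at least four in number.
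\item Each vanishing cycle $v\subset P$ lies in a $\pi$-null subsurface $S\subset F\sm\{p\}$ of genus two with one boundary component. Moreover, $S$ has a geometric symplectic basis $v,d,e,f$ on which its quadratic form takes the values $1,1,0,0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a generic immersed loop or arc that meets $D$. Its double points can be moved into $D$, by pushing them along the curve one at a time. This homotopy takes place in a small neighbourhood of the curve. If $n$ is large, we can then reroute the curve inside $H$, using one handle for each double point, so that it becomes embedded. Its image in $F_0$ is unchanged up to homotopy. Different curves may use the same handles.

(1) Since $\pi$ is finitely presented, the kernel of $\pi_1(F_0)\to\pi$ is normally generated by finitely many loops. Turn these into simple closed curves in $F\sm\{p\}$ as above. Pass each one once over a further handle, to make it nonseparating. Together with the $2n$ standard curves in $H$, they normally generate the kernel of $\pi_1(F)\to\pi$.

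(2) Since $v$ is homologically nontrivial in $P$, some properly embedded arc in $P$ meets $v$ transversely in one point. The map $\pi_1(\ol P)\to\pi$ is onto. So we can close this arc, by an arc in $\ol P\sm\{p\}$ that meets $D$, to a loop that is trivial in $\pi$. Apply the procedure above to the second arc. We obtain a $\pi$-null simple closed curve $d\subset F$ meeting $v$ once.

The curve $v$ bounds the core of its Lefschetz handle in $M$. Hence it is $\pi$-null and $q(v)=1$. Each handle of $H$ contains a nonseparating curve with $q=1$. After band summing $d$ with such a curve in an unused handle, if necessary, we have $q(d)=1$.

A regular neighbourhood of $v\cup d$ is a $\pi$-null one-holed torus. Let $S$ be its union with one more unused handle and a band joining the two. That handle has Arf invariant zero, so it contains the curves $e$ and~$f$.
\end{proof}

Fix such an $n$, and define
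\[ X_0:=M^\circ\cup_{K\times S^2}(Q\times S^2). \]
This is a Lefschetz fibration over $S^2$ with fibre $F$ and section $\{p\}\times S^2$. Its vanishing cycles are nonseparating by Lemma~\ref{lem:curves}(2).

Attaching $Q\times D^3$ to $M\times[0,1]$ along $K\times D^3\times\{1\}$ gives a bordism from $M$ to $X_0$. The $\xi$-structure extends over this bordism, by pulling back from $Q$. Thus $X_0$ is a $\xi$-fibration with $[X_0]=[M]$, and it induces the given structure on $F$. By Lemma~\ref{lem:curves}(1) it has a killing system.

\subsection{Removing the negative critical points}

\begin{lemma}\label{lem:positive}
For each vanishing cycle $v$ of $X_0$ there is a positive $\xi$-fibration $Z_v\to\Sigma_2$ with $[Z_v]\equiv0$ such that:
\begin{enumerate}
\item its fibre is $F$, with the given $\xi$-structure, and its section passes through~$p$;
\item $v$ is one of its vanishing cycles.
\end{enumerate}
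\end{lemma}

\begin{proof}
Let $S$ be as in Lemma~\ref{lem:curves}(2), and make $c$ constant on $S$. Cut $F$ along $\partial S$ and cap off with two discs. This writes $F=F'\#\widehat S$, where $F'$ has a $\xi$-structure and $\widehat S$ is a spin surface of genus two. The structures extend over the discs because $\partial S$ bounds the spin surface $S$.

By Lemmas~\ref{lem:models}(3) and~\ref{lem:curves}(2), we can identify $\widehat S$ with the fibre of $Z$ so that the spin structures agree and $v$ corresponds to $a_1$. We may also assume that the section of $Z$ passes through the centre of the capping disc.

Let $x\in F'$ be the centre of the other capping disc. Let $Z_v$ be the section sum of $Z$ and $F'\times\Sigma_2$, along the section of $Z$ and $\{x\}\times\Sigma_2$. Both sections are $\pi$-null. By Lemma~\ref{lem:sum}, $Z_v$ has a $\xi$-structure which induces the given one on the fibre $F$, and
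\[ [Z_v]=[Z]+[F'\times\Sigma_2]=[Z]\equiv0. \]
The vanishing cycles are nonseparating curves in $S$, and $v$ is among them. Finally, $\{p\}\times\Sigma_2$ is a $\pi$-null section of self-intersection zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fibration}]
Consider a negative critical point of $X_0$, with vanishing cycle $v$. Let $V\subset X_0$ be the preimage of a small disc about its critical value. Let $V'\subset Z_v$ be the preimage of a small disc about a critical value with vanishing cycle $v$.

Each of $V$ and $V'$ is $F\times D^2$ with a $2$-handle attached along $v$, and the two framings relative to the fibre are opposite. A reflection of the disc therefore lifts to an orientation reversing, fibre preserving diffeomorphism $V\to V'$. It is the identity on $F$, and it matches the product neighbourhoods of the two sections.

The sum $X_0\#_VZ_v$ is a Lefschetz fibration over $S^2\#\Sigma_2$, with fibre $F$ and one negative critical point fewer than $X_0$. By Lemma~\ref{lem:sum}(1) it has a $\xi$-structure, with class
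\[ [X_0]+[Z_v]\equiv[M]. \]
The joined section has self-intersection zero, and it is $\pi$-null by van Kampen's theorem. So the sum is again a $\xi$-fibration. The fibre, its $\xi$-structure, the killing system and the remaining negative vanishing cycles are unchanged. Repeat this for each negative critical point.
\end{proof}

\section{Correcting the fundamental group}\label{sec:killing}

We now adapt the construction in \cite[Section~4]{Gom95}, keeping track of the bordism class.

\begin{prop}\label{prop:kill}
Let $X$ be a positive $\xi$-fibration with fibre of genus $g$, base of genus $h$, and a killing system of $m$ curves. Then there is a minimal symplectic manifold $\widehat X$ with a $\xi$-structure such that:
\begin{enumerate}
\item $c$ induces an isomorphism $\pi_1(\widehat X)\to\pi$;
\item $\widehat X$ contains $m$ disjoint symplectic nuclei;
\item $[\widehat X]=[X]+m[K3]+[Z(h+1)]$;
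\item $\chi(\widehat X)=\chi(X)+4(g-1)+24m+\chi(Z(h+1))+4h$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f\colon X_1\to C_1$ be the fibre sum of $X$ and $F\times T^2$. It is a positive $\xi$-fibration over a surface of genus $h+1$, with
\[ [X_1]=[X],\qquad \chi(X_1)=\chi(X)+4(g-1). \]
Denote its section by $s$. There is a one-holed torus $C'\subset C_1$ over which $X_1$ is the product $F\times C'$, the section is constant, and $c$ is pulled back from~$F$.

We recall enough of the Thurston--Gompf construction \cite[Theorem~10.2.18]{GS} to locate some Lagrangian tori. One fixes a class $\zeta\in H^2(X_1;\R)$ that is positive on the fibres, and covers the base by open sets. Over each open set one chooses a closed $2$-form that represents $\zeta$, is symplectic on the fibres, and is standard near the critical points. A partition of unity on the base patches these into a closed form $\eta$. For small $t>0$, the form $\omega=f^*\omega_{C_1}+t\eta$ is symplectic, and $s$ is a symplectic surface.

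Take $\zeta$ to be Poincar\'e dual to $s$. Over $C'$ it is represented by the pullback of an area form on $F$, so we may use this as one of the local forms. After shrinking $C'$ slightly, $\omega$ is then a product form on $F\times C'$. The manifold $X_1$ is minimal, because it is a relatively minimal Lefschetz fibration over a surface of positive genus \cite{Sti00}.

Let $\gamma_1,\dots,\gamma_m$ be the killing system. Let $\beta_1,\dots,\beta_m$ be disjoint parallel copies of a nonseparating curve in $C'$. The tori
\[ T_i:=\gamma_i\times\beta_i\subset F\times C' \]
are Lagrangian and $\pi$-null, and have trivial normal bundles. They are disjoint from each other and from $s$. Since $\gamma_i$ and $\beta_i$ are nonseparating, $T_i$ meets some other product torus exactly once, so it is nonzero in real homology. By Lemma~\ref{lem:perturb} we may assume that all the $T_i$ and $s$ are symplectic.

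Form the sum of $X_1$ with a copy of $K3$ along each $T_i$, using the fibre of one of the two nuclei of that copy. Also form the sum with $Z(h+1)$, along $s$ and a regular fibre of $Z(h+1)$. Call the result $\widehat X$. The added manifolds are spin, hence minimal. So $\widehat X$ is a minimal symplectic manifold by Theorem~\ref{thm:gompf}. The unused nuclei give (2). Lemma~\ref{lem:sum} gives (3), and the formula for the Euler characteristic of a sum gives (4).

By Lemma~\ref{lem:sum}(3), $\pi_1(\widehat X)$ is obtained from $\pi_1(X_1)$ by killing the images of $\pi_1(s)$ and of all the $\pi_1(T_i)$. The group $\pi_1(X_1)$ is generated by $\pi_1(F)$ and $\pi_1(s)$. Hence the first map in
\[ \pi_1(F)/\langle\!\langle\gamma_1,\dots,\gamma_m\rangle\!\rangle\longrightarrow\pi_1(\widehat X)\xrightarrow{\ c_*\ }\pi \]
is surjective. The composite is an isomorphism, by the definition of a killing system. This proves (1).
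\end{proof}

\section{Signature, Euler characteristic and the main theorems}\label{sec:proofs}

\subsection{Simply connected blocks}

A \emph{block} is a simply connected, spin, symplectic $4$-manifold that contains two disjoint symplectic nuclei. The $K3$ surface is a block. The sum of two blocks, along the fibre of one nucleus from each, is again a block. Both $\chi$ and $\sigma$ are additive under this operation.

Simply connected spin symplectic manifolds with nonnegative signature are well known \cite{Par02}. We need examples with nuclei, and Proposition~\ref{prop:kill} supplies them.

\begin{lemma}\label{lem:blocks}
There is a block $Y_+$ of positive signature. Every sufficiently large multiple of $4$ is the Euler characteristic of a block of signature zero.
\end{lemma}

\begin{proof}
We use Proposition~\ref{prop:kill} with $\pi$ trivial and $w=0$. Let $X$ be a spin surface bundle with fibre genus $g\geq2$, base genus $h$ and a section of self-intersection zero. The $2g$ standard curves form a killing system. So $\widehat X$ is a block, with
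\begin{equation}\label{eq:sig}
\sigma(\widehat X)=\sigma(X)-32g+\sigma(Z(h+1)).
\end{equation}

Start with a surface bundle over a surface with positive signature \cite{Ati}, and let $g\geq2$ be the genus of its fibre $F$. Pulling back along a map of degree $r$ multiplies the signature by $r$. The fibre is nonzero in rational homology, so some closed connected surface maps to the total space with positive degree over the base. After pulling back to that surface, the bundle has a section. After passing to a finite cover of the base, the monodromy fixes every spin structure on $F$, and the self-intersection of the section is divisible by $2g-2$.

Graphs of diffeomorphisms give sections of $F\times F\to F$ with self-intersection $\pm(2g-2)$. Fibre sums with this bundle therefore make the self-intersection zero, without changing the signature. By Lemma~\ref{lem:spin} the result is spin. Let $\sigma_0>0$ be its signature and $h$ the genus of its base.

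Take the fibre sum of $a$ copies of this bundle. Then take the section sum of $b$ copies of the result, using parallel sections. We get a spin bundle $X$ with a section of self-intersection zero, fibre genus $bg$, base genus $ah$ and signature $ab\sigma_0$. By \eqref{eq:sig},
\[ \sigma(\widehat X)=b(a\sigma_0-32g)+\sigma(Z(ah+1)). \]
Choose $a$ with $a\sigma_0>32g$, and then choose $b$ large. This gives $Y_+$.

Next let $Y_g$ be the block obtained from the bundle $\Sigma_g\times T^2\to T^2$. Up to constants independent of $g$, it has $\chi=52g$ and $\sigma=-32g$. Let $Y'$ be the sum of $Y_2$ with two copies of $K3$. Then
\[ \sigma(Y_3)=\sigma(Y'),\qquad\chi(Y_3)=\chi(Y')+4. \]
All signatures of blocks are multiples of $16$. So we can sum both $Y'$ and $Y_3$ with the same numbers of copies of $Y_+$ and $K3$ to make their signatures zero. Their Euler characteristics are then $4j$ and $4j+4$ for some $j>0$, since $\chi+\sigma\equiv0\pmod4$. Sums of copies of these two blocks realise all large multiples of~$4$.
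\end{proof}

\subsection{Stable diffeomorphism}

The next statement contains Theorem~\ref{thm:stable}.

\begin{theorem}\label{thm:nucleus}
Every $4$-manifold $M$ is stably diffeomorphic to a minimal symplectic manifold $X$ that contains a symplectic nucleus.
\end{theorem}

\begin{proof}
Choose a $2$-connected $\xi$-structure on $M$. Propositions~\ref{prop:fibration} and~\ref{prop:kill} give a minimal symplectic manifold $X'$ with $[X']\equiv[M]$, for which $c$ is an isomorphism on fundamental groups. It contains at least four disjoint symplectic nuclei.

All further sums are along fibres of nuclei, with minimal manifolds in which the corresponding torus has simply connected complement. They preserve the fundamental group by Lemma~\ref{lem:sum}(3), and minimality by Theorem~\ref{thm:gompf}.

If $w=\infty$, first use two of the nuclei to sum $X'$ with two copies of the elliptic surface $E(3)$ along its fibre. This adds $2[E(3)]=3[K3]$ to the bordism class. The section of a nucleus and a section of $E(3)$ join to a sphere of self-intersection $-5$. So the universal cover is now not spin, and this persists under sums along the other nuclei.

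In every case we now have $[X']=[M]+r[K3]$ for some $r\in\Z$. Also $[Y_+]=-j[K3]$ with $j>0$. Choose $a,b\geq0$ with $r-aj+b=0$. Sum $X'$ successively with $a$ copies of $Y_+$ and $b$ copies of $K3$. Each block uses one nucleus and supplies another, so the result $X$ still contains a symplectic nucleus. Its $\xi$-structure is $2$-connected and $[X]=[M]$. Theorem~\ref{thm:kreck} completes the proof.
\end{proof}

\subsection{Homeomorphism}

We use two results on topological $4$-manifolds. First, if $\ks(M)=0$ then $M\#S_j$ is smoothable for some $j$ \cite[Section~8.6]{FQ}. Second, suppose that two compact, simply connected $4$-manifolds have the same homology sphere as boundary and have isometric even intersection forms. Then they are homeomorphic relative to the boundary \cite{FQ,Boy}.

\begin{proof}[Proof of Theorem~\ref{thm:homeo}]
The implications (2)$\Rightarrow$(1)$\Rightarrow$(3) hold for every $k$, as explained in the introduction. For (3)$\Rightarrow$(2), assume that $\ks(M)=0$. Smoothing some $M\#S_j$ and applying Theorem~\ref{thm:nucleus}, we obtain a homeomorphism
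\[ X\#S_a\cong M\#S_b, \]
where $X$ is minimal symplectic and contains a symplectic nucleus $N$ with fibre $T$. Since $\chi(X)=\chi(M)+2(b-a)$ and $X$ is almost complex, the congruence in (3) says that $k\equiv b-a\pmod 2$.

For such $k$, put $n=k-b+a$. This number is even. If $k$ is large, then $n\geq a$, and Lemma~\ref{lem:blocks} gives a block $Y$ with $\sigma(Y)=0$ and $\chi(Y)=2n$. The sum $X\#_TY$ is a minimal symplectic manifold. It is obtained from $X$ by replacing $N$ with $N\#_TY$.

With the framing chosen as in Lemma~\ref{lem:sum}(2) for the spin structures, $N\#_TY$ is spin. It is simply connected, and has signature zero and second Betti number $2+2n$. Its boundary is the homology sphere $\partial N$, so its intersection form is unimodular. That form is therefore a sum of $n+1$ hyperbolic planes. Hence $N\#_TY$ is homeomorphic to $N\#S_n$ relative to the boundary. It follows that
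\[ X\#_TY\cong X\#S_n\cong M\#S_{b+n-a}=M\#S_k.\qedhere \]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
For (1), take a connected sum with the $E_8$-manifold if necessary, to make the Kirby--Siebenmann invariant zero. Apply Theorem~\ref{thm:homeo} and collapse the added summands.

For (2), recall that $\Omega_4^{SO}(B\pi)\to H_4(\pi;\Z)$ is onto. By surgery, each class is represented by a smooth $4$-manifold with fundamental group $\pi$. Apply Theorem~\ref{thm:homeo} to that manifold.
\end{proof}

\section{Equivariant intersection forms for hyperbolic groups}\label{sec:forms}

We prove Theorem~\ref{thm:forms} by constructing two smooth manifolds whose equivariant intersection forms vanish identically. They are distinguished by the Rochlin invariant of a separating hypersurface, as in the work of Kreck, L\"uck and Teichner \cite{KLT}.

\subsection{The examples}

Let $Y$ be the result of $0$-surgery on the right-handed trefoil, and let $\mu\subset Y$ be a meridian. Attach a $2$-handle to $Y\times[0,1]$ along $\mu$, with framing $0$ or $-1$, and call the result $A_0$ or $A_1$ respectively. Then $A_j$ is a cobordism from $Y$ to $\Lambda_j$, where $\Lambda_0=S^3$ and $\Lambda_1$ is the Poincar\'e sphere. Each $A_j$ is simply connected, and is homotopy equivalent to $Y\cup_\mu D^2$ relative to $Y$. The group $H_2(A_j)$ is generated by a surface in~$Y$.

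Since $\Omega_3^{SO}(S^1)=0$, the manifold $Y$ bounds a compact connected $4$-manifold $R$ over which a generator of $H^1(Y;\Z)$ extends. We apply relative strict hyperbolisation to $R$; see \cite{CD} and \cite[Sections~2 and~4]{Bel}. It gives a compact connected $4$-manifold $E$ with boundary $Y$, and a map $E\to R$ that is a homeomorphism on the boundary and is surjective on homology. Moreover, the complex
\[ O:=E\cup\operatorname{cone}(Y) \]
is locally $\mathrm{CAT}(-1)$. So $O$ is aspherical, and $\Gamma=\pi_1(O)$ is an infinite torsion-free hyperbolic group. The restriction $H^1(E;\Z/2)\to H^1(Y;\Z/2)$ is onto. Consequently
\begin{equation}\label{eq:inj}
H^2(O;\Z/2)\to H^2(E;\Z/2)\quad\text{is injective.}
\end{equation}

The group $\Gamma$ has one end. To see this, consider the universal cover of the closed manifold $E\cup A_0\cup D^4$. It contains disjoint copies of $A_0\cup D^4$, which have $H_3=0$. Collapsing each to a point gives the contractible universal cover of $O$. So the cover has $H_3=0$, and Poincar\'e duality gives $H^1(\Gamma;\Z\Gamma)=0$.

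Carry out this construction twice, obtaining $E_i$, $O_i$ and $\Gamma_i$ for $i=1,2$. The second time, first add enough copies of $S^1\times S^3$ to $R$ that $b_1(\Gamma_2)>b_1(\Gamma_1)$. Define
\[ W_j:=(E_1\cup_YA_j)\cup_{\Lambda_j}-(E_2\cup_YA_j),\qquad j=0,1. \]
Both manifolds have fundamental group $\pi=\Gamma_1*\Gamma_2$, which is torsion-free and hyperbolic. As a model for $B\pi$, take $O_1$ and $O_2$ with their cone points joined by an interval. The classifying map $c_j\colon W_j\to B\pi$ sends $A_j\cup-A_j$ to the interval. The transverse preimage of the midpoint is $\Lambda_j$.

\begin{lemma}\label{lem:same}
The manifolds $W_0$ and $W_1$ satisfy (1), (2) and (3) of Theorem~\ref{thm:forms}.
\end{lemma}

\begin{proof}
In the universal cover of $W_j$, collapse each lift of $A_j\cup-A_j$ to a point. The result is contractible. So $\pi_2(W_j)$ is generated by the second homology of these lifts, and hence by surfaces in their boundaries. All intersection numbers between such classes vanish. Thus the equivariant intersection form of $W_j$ is zero, and its universal cover is spin.

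The two halves of $W_j$ are homotopy equivalent to $L_i=E_i\cup_\mu D^2$, for $i=1,2$. They meet in a homology sphere whose fundamental group maps trivially to both. By the van Kampen and Mayer--Vietoris theorems, the resulting map $L_1\vee L_2\to W_j$ is an isomorphism on $\pi_1$ and $\pi_2$. So $W_0$ and $W_1$ have the same Postnikov $2$-type over $B\pi$. This proves (1).

Since the universal covers are spin, $w_2(W_j)=c_j^*(u_j)$ for some $u_j\in H^2(\pi;\Z/2)$. Both $u_0$ and $u_1$ restrict to $w_2(E_i)$ on $E_i$. They are therefore equal by \eqref{eq:inj}, which proves (2).

Finally, both fundamental classes map to $[O_1]-[O_2]$, both signatures equal $\sigma(E_1)-\sigma(E_2)$, and $\chi(A_0)=\chi(A_1)$. This proves (3).
\end{proof}

\subsection{Distinguishing the stable classes}

\begin{lemma}\label{lem:different}
The manifolds $W_0$ and $W_1$ are not stably homeomorphic.
\end{lemma}

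\begin{proof}
Stably homeomorphic oriented smooth $4$-manifolds are stably diffeomorphic \cite{Gom84}. So suppose that $\phi\colon W_0\#S_a\to W_1\#S_a$ is a diffeomorphism. We place the summands $S_a$ in the copies of $E_1$.

The groups $\Gamma_1$ and $\Gamma_2$ are one-ended and not isomorphic. Every automorphism of $\Gamma_1*\Gamma_2$ is therefore, up to an inner automorphism, a free product $\theta_1*\theta_2$ of automorphisms of the factors. Realise the one induced by $\phi$ by a map $\theta\colon B\pi\to B\pi$ that preserves each $O_i$ and is the identity on the interval. Then $\theta\circ c_0$ and $c_1\circ\phi$ are homotopic.

Make the homotopy transverse to the midpoint of the interval. The preimage of the midpoint is a compact $4$-manifold $U$, with boundary a copy of $S^3$ and a copy of $\Lambda_1$. It has trivial normal bundle, and $w_2$ of the ambient manifold is pulled back from $B\pi$. Hence $U$ is spin.

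The preimage of the half of $B\pi$ containing $O_1$ is a compact $5$-manifold. Its boundary is the union of $U$ with
\[ (E_1\cup A_0)\#S_a\qquad\text{and}\qquad-\big((E_1\cup A_1)\#S_a\big). \]
These two pieces have signatures $\sigma(E_1)$ and $-\sigma(E_1)$. By Novikov additivity, $\sigma(U)=0$. Capping off $U$ with a $4$-ball and the $E_8$-plumbing now gives a closed smooth spin manifold of signature $\pm8$. This contradicts Rochlin's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
The manifolds $W_0$ and $W_1$ have the same Euler characteristic and signature. By Theorem~\ref{thm:homeo}, there is a single $k$ such that each $W_j\#S_k$ is homeomorphic to a symplectic manifold $M_j$. The conclusions of Lemmas~\ref{lem:same} and~\ref{lem:different} are preserved by connected sum with $S_k$ and by homeomorphism.
\end{proof}

\end{document}
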